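\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb, mathrsfs, enumerate}
\usepackage{thmtools, thm-restate}
\usepackage{hyperref}
\usepackage[a4paper,margin=2cm,centering]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\Prin}{\mathrm{Prin}}
\newcommand{\Cyl}{\mathrm{Cyl}}
\newcommand{\Tel}{\mathrm{Tel}}
\newcommand{\id}{\mathrm{id}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Compact universal bundles for profinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the classification of principal bundles with compact structure group when no local sections are assumed. We prove that every profinite group of finite cohomological dimension, for instance the group of $p$-adic integers, acts freely on a compact contractible space. The compact orbit space classifies all principal bundles over finite-dimensional paracompact bases. In particular the Borsuk--Ulam-type conjecture of Baum, D\k{a}browski and Hajac is false, and we give an explicit counterexample on an infinite product of $3$-spheres. Among compact groups that are abelian or $p$-adic analytic, the conjecture fails exactly for the nontrivial torsion-free profinite ones.
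\end{abstract}

\tableofcontents

\section{Introduction}

A classifying space for a topological group $G$ is obtained by letting $G$ act principally on a contractible space and passing to orbits. The usual choices are Milnor's infinite join \cite{Milnor} and the geometric realization of the universal simplicial bundle. Both are infinite increasing unions. For a nontrivial compact Lie group some noncompactness is forced: by the Borsuk--Ulam theorem, such a group acts freely on no compact contractible space. The purpose of this paper is to show that many other compact groups, the $p$-adic integers $\ZZ_p$ among them, have a \emph{compact} universal bundle.

We first describe the setting. Roberts and Stevenson \cite{RS} proved a classification theorem for principal bundles in parametrized spaces (see also \cite{Stevenson}). Their notion of principal bundle has two parts: the action is principal, and the projection has local sections. Their structure groups are well-sectioned, which over a point means well-pointed. An infinite profinite group is never well-pointed, and its free actions, which are inverse systems of finite regular coverings, need not have local sections. We therefore keep only the first part of the definition.

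Throughout, compact spaces are Hausdorff and $G$ is a compact group. A \emph{principal $G$-bundle} over $M$ is a Hausdorff space $P$ with a free continuous action of $G$ and an identification $P/G\cong M$. We write $\Prin_G(M)$ for the set of isomorphism classes. Our main result is the following.

\begin{restatable}{theorem}{mainthm}\label{thm:main}
Let $G$ be a profinite group which is residually of finite cohomological dimension. Then $G$ acts freely on a compact contractible space $E$, which is metrizable if $G$ is. Moreover, pulling back $E\to E/G$ defines a bijection
\[
[M,E/G]\cong \Prin_G(M)
\]
for every paracompact Hausdorff space $M$ that is finite-dimensional or locally contractible.
\end{restatable}

Here $[-,-]$ denotes homotopy classes of maps, and dimension means covering dimension. The hypothesis on $G$ says that its quotients of finite cohomological dimension separate points (Definition~\ref{def:residual}). It holds for torsion-free abelian profinite groups, torsion-free compact $p$-adic Lie groups, free profinite groups, and the absolute Galois groups of $p$-adic fields and of totally imaginary number fields.

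The first step towards Theorem~\ref{thm:main} can be seen in a concrete example. We write $X*Y$ for the join of two compact $G$-spaces, with the diagonal action.

\begin{restatable}{theorem}{examplethm}\label{thm:example}
Let $p$ be a prime and put $q_m=p^{2^m}$. Let $a\in\ZZ_p$ act on the $m$-th factor of $X=\prod_{m\geq 0}S^3$ as multiplication by $\exp(2\pi i a/q_m)$. This action is free, and there is a $\ZZ_p$-equivariant map $X*\ZZ_p\to X$.
\end{restatable}

The space $X$ is far from contractible. The passage from maps out of joins to compact contractible spaces is made by the next theorem, which is the main technical ingredient of Theorem~\ref{thm:main}.

\begin{restatable}{theorem}{compactthm}\label{thm:compact}
Let $K$ be a nonempty compact $G$-space which admits a $G$-map $K*K\to K$. Then there are a compact $G$-space $E$ and $G$-maps $K\to E\to K$ such that any two $G$-maps from a given $G$-space to $E$ are $G$-homotopic. If $K$ is metrizable then so is $E$.
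\end{restatable}

In the opposite direction, an Euler class argument restricts the groups that can occur.

\begin{restatable}{proposition}{necessaryprop}\label{prop:necessary}
Suppose that there are a nonempty compact free $G$-space $X$ and a $G$-map $X*G\to X$. Then $G$ is profinite and torsion-free.
\end{restatable}

For two large classes of groups these results give a complete answer.

\begin{restatable}{corollary}{criterion}\label{cor:criterion}
Let $G$ be a compact group which is abelian, or which has an open profinite subgroup of finite cohomological dimension. The following are equivalent:
\begin{enumerate}[\upshape(i)]
\item $G$ acts freely on a compact contractible space;
\item there are a nonempty compact free $G$-space $X$ and a $G$-map $X*G\to X$;
\item $G$ is profinite and torsion-free.
\end{enumerate}
\end{restatable}

The second class contains all compact $p$-adic Lie groups \cite{Lazard}.

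Our motivation is a conjecture of Baum, D\k{a}browski and Hajac \cite{BDH}. Passing from $X$ to $X*G$ is one step of Milnor's construction, and the conjecture says that this step can never be undone: if a nontrivial compact group $G$ acts freely on a compact space $X$, then there is no $G$-map $X*G\to X$. For the antipodal action on a sphere this is the Borsuk--Ulam theorem. The conjecture was proved for groups with torsion and reduced to the groups $\ZZ_p$ \cite{Passer,CP}; see \cite{DHN} for quantum groups. Chirvasitu, D\k{a}browski and Tobolski \cite{CDT} proved it for locally trivial bundles. They also related it, through a conjecture of Ageev on Menger compacta, to the weak Hilbert--Smith conjecture.

Theorem~\ref{thm:example} disproves the conjecture, and hence also its noncommutative form (the conjecture of type~1 in \cite{BDH}), which contains it as a special case. We know of no earlier counterexample. Theorem~\ref{thm:main} disproves even the weaker assertion that a compact free $G$-space cannot be contractible. Our spaces are built from infinite products, and they decide neither Ageev's conjecture nor the Hilbert--Smith conjecture.

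Several earlier ideas enter the proofs. It is classical that equivariant maps between spheres can lower dimension when a cyclic group acts on the target through a proper quotient \cite{Stolz,Meyer}. Inverse limits of such maps give free actions of $\ZZ_p$ on cell-like compacta; as far as we know, actions of this kind go back to unpublished work of Bestvina and Edwards. We take the \emph{product} of the terms in place of their inverse limit. The bonding maps then combine into a shift, and their null-homotopies need satisfy no compatibility. The proof of Theorem~\ref{thm:compact} uses Mather's mapping torus argument \cite{Mather} and an equivariant form of Ferry's construction of compact models for dominated spaces \cite{Ferry}, which we prove in full.

The paper is arranged as follows. Section~\ref{sec:spaces} collects facts about joins and mapping cylinders. Section~\ref{sec:groups} constructs a compact free $G$-space $K$ with a map $K*K\to K$, and Section~\ref{sec:bundles} treats principal bundles without local sections. Theorem~\ref{thm:example} is proved in Section~\ref{sec:BU}, which can be read on its own. In Section~\ref{sec:universal} we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:criterion} from Theorem~\ref{thm:compact} and Proposition~\ref{prop:necessary}, whose proofs occupy Sections~\ref{sec:proofcompact} and~\ref{sec:proofnecessary}.

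\section{Equivariant spaces and joins}\label{sec:spaces}

This section fixes notation and records the elementary homotopy theory that we use. We write $I=[0,1]$, and $\simeq_G$ for both $G$-homotopy and $G$-homotopy equivalence. A space with no specified action carries the trivial action. The words \emph{contractible} and \emph{null-homotopic} always ignore the action.

The join $X*Y$ of nonempty compact $G$-spaces is the quotient of $X\times I\times Y$ that collapses $Y$ at time $0$ and $X$ at time $1$. It is compact and functorial. The inclusion $X\subset X*Y$ is a $G$-cofibration, since $X$ has an invariant mapping cylinder neighborhood.

We write $K^{*n}$ for the join of $n$ copies of $K$. A point of $K^{*n}$ consists of weights $t_1,\dots,t_n\geq 0$ with sum $1$, together with an entry $x_i\in K$ in each slot $i$ with $t_i>0$. Let $K^{*\infty}=\bigcup_nK^{*n}$, with the colimit topology. Finite products commute with increasing sequential unions of compact spaces. Hence the action on $K^{*\infty}$ is continuous, and the continuity of the homotopies below can be checked on finite joins.

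The next lemma is the usual uniqueness argument for Milnor's construction.

\begin{lemma}\label{lem:join}
Let $K$ be a nonempty compact $G$-space. Any two $G$-maps from a $G$-space to $K^{*\infty}$ are $G$-homotopic.
\end{lemma}

\begin{proof}
Put $Y=K^{*\infty}$. It suffices to treat the two projections $Y\times Y\to Y$. For $k\geq 0$ let $\sigma_k\colon Y\to Y$ leave the first $k$ entries in place and move the entry in slot $i>k$, with its weight, to slot $2i$. For $k\geq1$, transferring the weight of the $k$-th entry linearly from slot $k$ to the vacant slot $2k$ is a $G$-homotopy from $\sigma_k$ to $\sigma_{k-1}$. Perform it during $[2^{-k},2^{-k+1}]$. On $K^{*n}$ the homotopies with $k>n$ are stationary at the inclusion, so together they give $\id\simeq_G\sigma_0$.

Thus the identity is $G$-homotopic to a map that uses only even slots. Replacing $2i$ by $2i+1$, it is also $G$-homotopic to a map that uses only odd slots. Apply these two deformations to the two projections, and join the results by linear interpolation of the weights.
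\end{proof}

We write $\Cyl(\alpha)$ for the mapping cylinder of a $G$-map $\alpha$. We shall use the following standard facts (see \cite[Chapters 4 and 5]{tDAT}). Their proofs involve only the given maps and homotopies and the cylinder coordinates, and so hold equivariantly.
\begin{enumerate}[(C1)]
\item If $\alpha\simeq_G\alpha'\colon A\to B$, then $\Cyl(\alpha)\simeq_G\Cyl(\alpha')$ relative to the two ends $A\sqcup B$.
\item For $\alpha\colon A\to B$ and $\beta\colon B\to C$ we have $\Cyl(\alpha)\cup_B\Cyl(\beta)\simeq_G\Cyl(\beta\alpha)$ relative to $A\sqcup C$.
\item Suppose two diagrams of shape $A_1\leftarrow A_0\to A_2$ are related by $G$-homotopy equivalences making both squares commute up to $G$-homotopy. Then their double mapping cylinders are $G$-homotopy equivalent.
\end{enumerate}
A double mapping cylinder of compact spaces is compact, and is metrizable when the three spaces are.

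\section{Profinite groups}\label{sec:groups}

In this section we construct the spaces to which Theorem~\ref{thm:compact} will be applied. A profinite group $G$ has \emph{cohomological dimension at most $d$} if the continuous cohomology $H^n(G;A)$ vanishes for all $n>d$ and all discrete torsion $G$-modules $A$. In that case
\begin{equation}\label{eq:scd}
H^n(G;A)=\varinjlim_N H^n(G/N;A^N)=0\qquad (n\geq d+2)
\end{equation}
for \emph{every} discrete $G$-module $A$, where $N$ runs over the open normal subgroups \cite[Chapter I, \S\S2.2 and 3.2]{SerreGC}.

\begin{definition}\label{def:residual}
A profinite group $G$ is \emph{residually of finite cohomological dimension} if there are closed normal subgroups $H_j$ with trivial intersection such that each $G/H_j$ has finite cohomological dimension.
\end{definition}

For an open normal subgroup $N$, the join $(G/N)^{*(r+1)}$ is a finite free $G/N$-complex. It has dimension $r$ and is $(r-1)$-connected. The next lemma says that complexes of arbitrarily large dimension map to it, provided they are free for a sufficiently large finite quotient.

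\begin{lemma}\label{lem:obstruction}
Let $G$ have cohomological dimension at most $d$, and put $r=\max(d+1,2)$. For every open normal subgroup $N$ and every $n\geq 0$ there is an open normal subgroup $N'\subset N$ such that every free $G/N'$-CW complex of dimension at most $n$ admits a $G$-map to $T=(G/N)^{*(r+1)}$.
\end{lemma}

\begin{proof}
For $n\leq r$ we may take $N'=N$, since $T$ is $(r-1)$-connected. Suppose that $N'$ works for some $n\geq r$. Put $Q'=G/N'$, let $EQ'$ be a contractible free $Q'$-CW complex, and choose a $G$-map $g\colon (EQ')^{(n)}\to T$ on its $n$-skeleton. As $T$ is simply connected, $g$ has an obstruction class \cite[Chapter II, \S3]{tDTG}
\[
o(g)\in H^{n+1}(Q';\pi_nT).
\]
The group $\pi_nT$ is a discrete $G$-module on which $N$ acts trivially, and $n+1\geq d+2$. By~\eqref{eq:scd}, $o(g)$ inflates to zero in the cohomology of $Q''=G/N''$ for some open normal $N''\subset N'$.

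Choose a cellular $G$-map $c\colon EQ''\to EQ'$. By naturality the obstruction class of $gc$ is the inflation of $o(g)$, and so vanishes. After a change on the $n$-cells, $gc$ therefore extends to a $G$-map $(EQ'')^{(n+1)}\to T$. Every free $Q''$-CW complex of dimension at most $n+1$ maps equivariantly to this skeleton, so $N''$ works for $n+1$.
\end{proof}

Now let $G$ be residually of finite cohomological dimension, with subgroups $H_j$ as in Definition~\ref{def:residual}. If $G$ is metrizable then $G\setminus\{1\}$ is Lindel\"of, and we choose the family $(H_j)$ to be countable. Let $r_j$ be the integer that Lemma~\ref{lem:obstruction} attaches to $G/H_j$, and define
\begin{equation}\label{eq:K}
K=\prod_{j,N}T_{j,N},\qquad T_{j,N}=(G/N)^{*(r_j+1)},
\end{equation}
where for each $j$ the index $N$ runs over the open normal subgroups of $G$ containing $H_j$.

\begin{proposition}\label{prop:K}
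The space $K$ is a compact free $G$-space, metrizable if $G$ is, and there is a $G$-map $K*K\to K$.
\end{proposition}

\begin{proof}
Every point of $T_{j,N}$ has stabilizer $N$, and the subgroups $N$ that occur have trivial intersection. Hence the action on $K$ is free. If $G$ is metrizable, the product is countable.

A map into a product may be defined one coordinate at a time. Given $(j,N)$, apply Lemma~\ref{lem:obstruction} to $G/H_j$ with $n=2r_j+1$, obtaining $H_j\subset N'\subset N$. The join $T_{j,N'}*T_{j,N'}$ is a free $G/N'$-complex of dimension $2r_j+1$. So the projection $K\to T_{j,N'}$ and the lemma give $G$-maps
\[
K*K\longrightarrow T_{j,N'}*T_{j,N'}\longrightarrow T_{j,N}.\qedhere
\]
\end{proof}

Finite cohomological dimension is needed here so that $r_j$, and hence $n$, does not depend on $N'$.

\section{Profinite principal bundles}\label{sec:bundles}

In this section we check that the formal steps in the classification of principal bundles survive without local sections. The group $G$ is profinite and all bases are Hausdorff.

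Since $G$ is compact, the projection $P\to M$ of a principal bundle is open and proper. Principal bundles pull back along arbitrary maps. A $G$-map of principal bundles covering the identity of $M$ is a proper continuous bijection, hence an isomorphism. Consequently a $G$-map $P\to P'$ covering $g\colon M\to M'$ identifies $P$ with $g^*P'$. For each open normal subgroup $N$, the quotient $P/N\to M$ is a finite regular covering. The map $P\to\varprojlim_N P/N$ is again a proper continuous bijection, hence a homeomorphism.

\begin{lemma}\label{lem:invariance}
Homotopic maps induce isomorphic principal $G$-bundles.
\end{lemma}

\begin{proof}
Let $P$ be a principal bundle over $M\times I$, and let $P_0$ be its restriction to $M\times\{0\}$. For each $N$, the map $P_0\times I\to M\times I$ has a unique lift to the covering $P/N$ extending the quotient map on $P_0\times\{0\}$. By uniqueness these lifts are equivariant and compatible. They define a $G$-map $P_0\times I\to P$ over $M\times I$, which is an isomorphism.
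\end{proof}

\begin{lemma}\label{lem:maptoK}
Let $G$ be residually of finite cohomological dimension and let $K$ be as in~\eqref{eq:K}. Every principal $G$-bundle $P$ over a finite-dimensional paracompact space $M$ admits a $G$-map to $K$.
\end{lemma}

\begin{proof}
Let $n=\dim M$. Given $(j,N)$, choose $N'$ by applying Lemma~\ref{lem:obstruction} to $G/H_j$ and $n$. Every open cover of $M$ is refined by a cover that is a union of $n+1$ families of pairwise disjoint open sets \cite{Ostrand}. Hence $M$ is a union of $n+1$ open sets over each of which the covering $P/N'$ is trivial. The trivializations and a subordinate partition of unity give the second map in
\[
P\longrightarrow P/N'\longrightarrow (G/N')^{*(n+1)}\longrightarrow T_{j,N},
\]
and the lemma gives the third. These composites are the coordinates of a $G$-map $P\to K$.
\end{proof}

\section{Joins and the Borsuk--Ulam property}\label{sec:BU}

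In this section we give the explicit counterexample to the conjecture of Baum, D\k{a}browski and Hajac. We start from a known observation (compare \cite{CDT}).

\begin{lemma}\label{lem:null}
Let $X$ be a nonempty compact $G$-space. If some $G$-map $f\colon X\to X$ is null-homotopic, then there is a $G$-map $X*G\to X$.
\end{lemma}

\begin{proof}
Let $H\colon X\times I\to X$ be a homotopy from $f$ to a constant $x_0$, and put
\[
F(x,t,g)=g\,H(g^{-1}x,t).
\]
Then $F(x,0,g)=f(x)$ does not depend on $g$, and $F(x,1,g)=gx_0$ does not depend on $x$. Thus $F$ descends to $X*G$, and $F(hx,t,hg)=hF(x,t,g)$.
\end{proof}

\examplethm*

\begin{proof}
Let $S_m\subset\CC^2$ be the $m$-th factor. The stabilizer of each of its points is $q_m\ZZ_p$, so the action on $X$ is free.

Fix $m$ and write $q=q_m$, so that $q_{m+1}=q^2$. The map
\[
\psi\colon S_{m+1}\to S_m,\qquad \psi(z,w)=\frac{(z^q,w^q)}{\|(z^q,w^q)\|},
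\]
is equivariant and has degree $q^2$. The group $\ZZ/q^2$ acts freely on $S_{m+1}$, and it preserves the orientations of both spheres. Choose a closed ball in $S_{m+1}$ whose $q^2$ translates are disjoint. Alter $\psi$ on this ball, relative to its boundary, by the element $-1$ of $\pi_3(S_m)=\ZZ$. Extend the alteration equivariantly to the translates. Each ball changes the degree by $-1$, so we obtain an equivariant map $\phi_m\colon S_{m+1}\to S_m$ of degree $0$. By Hopf's theorem there is a null-homotopy $h_m\colon S_{m+1}\times I\to S_m$ of $\phi_m$.

The map
\[
f\colon X\to X,\qquad f(x_0,x_1,x_2,\dots)=(\phi_0(x_1),\phi_1(x_2),\dots),
\]
is equivariant, and $(x,t)\mapsto (h_m(x_{m+1},t))_{m\geq0}$ is a null-homotopy of it. Now apply Lemma~\ref{lem:null}.
\end{proof}

\section{Compact universal bundles}\label{sec:universal}

We now prove the main theorem and its corollary, assuming Theorem~\ref{thm:compact} and Proposition~\ref{prop:necessary}.

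\mainthm*

\begin{proof}
Let $K$ be the space~\eqref{eq:K}. By Proposition~\ref{prop:K} we may apply Theorem~\ref{thm:compact} to it. We obtain a compact $G$-space $E$, metrizable if $G$ is. The action on $E$ is free because $E$ maps equivariantly to $K$.

Choose $x_0\in E$, and let $G$ act on $G\times E$ through the first factor only. The $G$-maps $(g,x)\mapsto gx$ and $(g,x)\mapsto gx_0$ from $G\times E$ to $E$ are $G$-homotopic. Restricting a homotopy to $\{1\}\times E$ contracts $E$.

By Lemma~\ref{lem:invariance}, pullback defines a map $[M,E/G]\to\Prin_G(M)$ for every Hausdorff space $M$. Suppose that $g_0,g_1\colon M\to E/G$ induce isomorphic bundles. Then they are covered by two $G$-maps $P\to E$ from a single bundle $P$. A $G$-homotopy between these descends to a homotopy from $g_0$ to $g_1$. This proves injectivity.

For surjectivity we must find a $G$-map $P\to E$ for each principal bundle $P$ over $M$. If $M$ is paracompact and finite-dimensional, compose the map of Lemma~\ref{lem:maptoK} with $K\to E$. If $M$ is paracompact and locally contractible, then $P$ is locally trivial by Lemma~\ref{lem:invariance}. The associated bundle $P\times_GE\to M$ is then numerable with contractible fiber, so it has a section \cite[Corollary 2.8]{Dold}. A section is the same thing as a $G$-map $P\to E$.
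\end{proof}

\criterion*

\begin{proof}
Lemma~\ref{lem:null}, applied to the identity map, shows that (i) implies (ii). Proposition~\ref{prop:necessary} shows that (ii) implies (iii).

Assume (iii). If $G$ is abelian, its Pontryagin dual is a divisible torsion group. So $G$ is a product of groups $\ZZ_p$, for various primes $p$, and each of these has cohomological dimension $1$. If $G$ has an open subgroup of finite cohomological dimension, then $G$ itself has finite cohomological dimension. Indeed, by Serre's theorem \cite{Serre}, a profinite group with no element of order $p$ has the same cohomological $p$-dimension as its open subgroups. In both cases Theorem~\ref{thm:main} gives (i).
\end{proof}

The projection $E\to E/G$ is an inverse limit of finite coverings. It is therefore a fibration with totally disconnected fiber $G$, and $E/G$ is a compact aspherical space with fundamental group $G$. When $G\neq1$ the projection is not locally trivial, by Lemma~\ref{lem:null} and the theorem of \cite{CDT} quoted in the introduction. We have not determined whether condition (iii) implies (i), or (ii), for every compact group.

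\section{Proof of Theorem~\ref{thm:compact}}\label{sec:proofcompact}

\compactthm*

By Lemma~\ref{lem:join}, the infinite join $K^{*\infty}$ has the required uniqueness property, but it is not compact. We show first that it is dominated by $K$, and then that domination suffices to produce a compact model.

\begin{lemma}\label{lem:domination}
If there is a $G$-map $\mu\colon K*K\to K$, then there is a $G$-map $K^{*\infty}\to K$.
\end{lemma}

\begin{proof}
Let $f$ and $f'$ be the restrictions of $\mu$ to the two ends of the join. For $G$-maps $a,b\colon Z\to K$, the formula $(z,t)\mapsto\mu(a(z),t,b(z))$ gives $fa\simeq_Gf'b$. In particular $fb\simeq_Gf'b$, and so
\begin{equation}\label{eq:fab}
fa\simeq_G fb\qquad\text{for all $G$-maps }a,b\colon Z\to K.
\end{equation}
Define $g_n\colon K^{*n}\to K$ by $g_1=\id$ and $g_{n+1}=\mu\circ(g_n*\id)$. By~\eqref{eq:fab}, the restriction of $fg_{n+1}$ to $K^{*n}$ is $G$-homotopic to $fg_n$. The inclusions $K^{*n}\subset K^{*(n+1)}$ are $G$-cofibrations. We can therefore replace the maps $fg_n$ inductively by $G$-homotopic maps, each extending the preceding one. Their union is the required map.
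\end{proof}

For the trivial group the following result is due to Ferry \cite{Ferry}, and the use of a spiral in its proof is his idea.

\begin{proposition}\label{prop:ferry}
Let $Y$ be a $G$-space and $K$ a compact $G$-space. Suppose that there are $G$-maps $u\colon Y\to K$ and $d\colon K\to Y$ with $du\simeq_G\id_Y$. Then $Y$ is $G$-homotopy equivalent to a compact $G$-space, which is metrizable if $K$ is.
\end{proposition}

\begin{proof}
Let $\cW$ be the class of compact metrizable spaces $W$, with trivial action, for which $Y\times W$ is $G$-homotopy equivalent to a compact $G$-space (a metrizable one, if $K$ is metrizable). We must show that a point belongs to $\cW$.

The class $\cW$ is closed under homotopy equivalence of compact metrizable spaces and under finite disjoint unions. It is also closed under double mapping cylinders. To see this, let $W_1\leftarrow W_0\to W_2$ be a diagram in $\cW$. The product of $Y$ with its double mapping cylinder is the double mapping cylinder of the spaces $Y\times W_i$; here we use that the product of a proper surjection with an identity map is a quotient map. Choose compact models $Z_i\simeq_GY\times W_i$, transport the two maps to obtain $Z_1\leftarrow Z_0\to Z_2$, and apply (C3).

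We now show that $\cW$ contains the circle and two spirals, and assemble a disk from them.

\medskip\noindent\emph{Step 1: the circle.} Put $e=ud\colon K\to K$. Let $\widetilde T=\Tel(e)$ be the doubly infinite mapping telescope, that is, the quotient of $\bigsqcup_{n\in\ZZ}K\times[n,n+1]$ in which the point $(x,n+1)$ of the $n$-th piece is identified with the point $(e(x),n+1)$ of the next. It has a $G$-invariant height function $h\colon\widetilde T\to\RR$, and an action of $\ZZ$ whose generator $\tau$ raises the height by $1$. Moving forward along the cylinders defines a semiflow $(\theta_s)_{s\geq0}$, which commutes with $G\times\ZZ$ and satisfies $h\theta_s=h+s$. The mapping torus $T=\widetilde T/\ZZ$ is compact.

Let $\Tel(d,u)$ be the telescope of $\cdots\to K\to Y\to K\to Y\to\cdots$, with the copies of $K$ at the integers and those of $Y$ at the half-integers. Applying (C2) twice and then (C1), periodically, gives $(G\times\ZZ)$-homotopy equivalences
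\[
\widetilde T=\Tel(ud)\simeq\Tel(d,u)\simeq\Tel(du)\simeq\Tel(\id_Y)=Y\times\RR .
\]
In the last three expressions the copies of $Y$ are kept at the half-integers. Each of the three equivalences, together with its inverse and the two homotopies, preserves a decomposition into blocks of height $1$. Hence we obtain $(G\times\ZZ)$-maps
\[
a\colon\widetilde T\to Y\times\RR,\qquad b\colon Y\times\RR\to\widetilde T,
\]
$(G\times\ZZ)$-homotopies $ba\simeq\id$ and $ab\simeq\id$, and a constant $R>0$ such that these maps and homotopies change the height of every point by at most $R$. Dividing by $\ZZ$ gives $T\simeq_GY\times S^1$. Thus $S^1\in\cW$.

\medskip\noindent\emph{Step 2: the double spiral.} Let $C=\ZZ\cup\{-\infty,+\infty\}$, with the order topology. Form the quotients
\[
W=(\RR\times C)/\ZZ,\qquad Z=(\widetilde T\times C)/\ZZ,
\]
where the generator of $\ZZ$ acts by $(r,c)\mapsto(r+1,c-1)$ and $(z,c)\mapsto(\tau z,c-1)$. These are bundles with fiber $C$ over $S^1$ and over $T$. So both are compact, $W$ is metrizable, and $Z$ is metrizable if $K$ is. The formulas $r+c$ and $h(z)+c$ define continuous functions on $W$ and $Z$ with values in $[-\infty,\infty]$; we call both $\ell$. On $W$, the function $\ell$ maps the set where it is finite homeomorphically onto $\RR$. Thus $W$ is a line whose ends spiral onto the two circles $\ell=\pm\infty$.

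Multiply $a$, $b$ and the homotopies of Step 1 by $\id_C$, and divide by $\ZZ$. This gives mutually inverse $G$-homotopy equivalences between $Z$ and $Y\times W$, which we still call $a$ and $b$. Hence $W\in\cW$. These maps and homotopies change the finite values of $\ell$ by at most $R$, and they preserve the infinite values.

\medskip\noindent\emph{Step 3: the single spiral.} For $t\in\RR$ let $W_t\subset W$ and $Z_t\subset Z$ be the compact subsets on which $\ell\geq t$. The semiflow $\theta$ induces an equivariant semiflow on $Z$ which raises $\ell$ at unit speed, and translation in $\RR$ does the same on $W$. It follows that for $s<t$ the inclusion $Z_t\subset Z_s$ is a $G$-homotopy equivalence, with inverse $\theta_{t-s}$. The same holds for $Y\times W_t\subset Y\times W_s$.

By the bound in Step 2, the maps $a$ and $b$ restrict to
\[
Z_{3R}\xrightarrow{\ a\ }Y\times W_{2R}\xrightarrow{\ b\ }Z_R\xrightarrow{\ a\ }Y\times W_0,
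\]
and both composites of two consecutive arrows are $G$-homotopic to inclusions. These composites are therefore $G$-homotopy equivalences. So the middle arrow has a left and a right $G$-homotopy inverse, and is itself a $G$-homotopy equivalence. Thus $W_{2R}\in\cW$. Since all the $W_t$ are homeomorphic, $W_1\in\cW$.

\medskip\noindent\emph{Step 4: the disk.} Write $W=A\cup J$, where $A=\{|\ell|\geq1\}$ and $J=\{|\ell|\leq1\}$. We identify $J$ with $[-1,1]$. The reflection $[r,c]\mapsto[-r,-c]$ of $W$ exchanges $\{\ell\leq-1\}$ and $W_1$. Hence $A\cong W_1\sqcup W_1$ belongs to $\cW$. So does
\[
W'=(A\times I)\cup(W\times\{0,1\})\subset W\times I,
\]
because it is the double mapping cylinder of $W\leftarrow A\to W$. Also $W\times I\in\cW$ by Step 2.

The space $W\times I$ is obtained from $W'$ by attaching the square $J\times I$ along its boundary $\Sigma\subset W'$. This boundary is a circle, so $\Sigma\in\cW$ by Step 1. Truncating $\ell$ to $[-1,1]$ defines a retraction $\rho\colon W'\to\Sigma$. The double mapping cylinder of
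\[
W\times I\longleftarrow W'\xrightarrow{\ \rho\ }\Sigma
\]
therefore belongs to $\cW$. The left-hand map is a cofibration, so this double mapping cylinder is homotopy equivalent to the pushout. As $\rho$ is the identity on $\Sigma$, the pushout is the square $J\times I$. It is contractible, and hence a point belongs to $\cW$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Let $Y=K^{*\infty}$. Let $d\colon K\to Y$ be the inclusion, and let $u\colon Y\to K$ be the map of Lemma~\ref{lem:domination}. By Lemma~\ref{lem:join} we have $du\simeq_G\id_Y$. Proposition~\ref{prop:ferry} gives a compact $G$-space $E\simeq_GY$, metrizable if $K$ is. Composing this equivalence with $d$ and $u$ yields $G$-maps $K\to E\to K$. The property in Lemma~\ref{lem:join} is invariant under $G$-homotopy equivalence, so it holds for $E$.
\end{proof}

\section{Proof of Proposition~\ref{prop:necessary}}\label{sec:proofnecessary}

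\necessaryprop*

The exclusion of torsion is known \cite{Passer,CP}. We include it because one argument covers both assertions.

\begin{proof}
Suppose that $G$ has torsion or is not totally disconnected. Then $G$ has a closed subgroup $A$ which is either cyclic of prime order, or nontrivial, connected and abelian. In the second case we use that a compact connected group is the union of its connected closed abelian subgroups \cite[Chapter 9]{HM}. Restriction gives an $A$-map $X*A\to X$. Iterating gives $A$-maps $X*A^{*n}\to X$, and hence $A^{*n}\to X$, for every $n$.

Choose a nontrivial character $\chi$ of $A$, and let $\CC_\chi$ be the corresponding representation. Given $x\in X$, extend the function $ax\mapsto\chi(a)$ from the orbit $Ax$ to $X$, and average over $A$. The result is an $A$-map $X\to\CC_\chi$ taking the value $1$ at $x$. By compactness, finitely many such maps form a nowhere vanishing $A$-map $X\to\CC_\chi^k$. Taking $n=2k+2$, we obtain a nowhere vanishing $A$-map $A^{*n}\to\CC_\chi^k$.

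The compact space $A^{*n}$ is the inverse limit of the joins $L^{*n}$, where $L$ runs over the Lie quotients of $A$ through which $\chi$ factors. By the Stone--Weierstrass theorem and averaging, our map is a uniform limit of equivariant maps that factor through such joins. So for some $L$ there is a nowhere vanishing $L$-map $L^{*n}\to\CC_\chi^k$. The Euler class $c_1(\chi)^k$ of the associated vector bundle on $L^{*n}/L$ must then vanish.

On the other hand, $L^{*n}$ is a $2k$-connected free $L$-space, so
\[
H^{2k}(BL;\ZZ)\cong H^{2k}(L^{*n}/L;\ZZ).
\]
The group $L$ is cyclic of prime order or a torus, and $\chi$ is nontrivial. In either case every power of $c_1(\chi)$ is nonzero in $H^*(BL;\ZZ)$. This contradiction proves the proposition.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDH} P.~F.~Baum, L.~D\k{a}browski and P.~M.~Hajac, \emph{Noncommutative Borsuk--Ulam-type conjectures}, Banach Center Publ. \textbf{106} (2015), 9--18.

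\bibitem{CDT} A.~Chirvasitu, L.~D\k{a}browski and M.~Tobolski, \emph{The weak Hilbert--Smith conjecture from a Borsuk--Ulam-type conjecture}, preprint.

\bibitem{CP} A.~Chirvasitu and B.~Passer, \emph{Compact group actions on topological and noncommutative joins}, Proc. Amer. Math. Soc. \textbf{146} (2018).

\bibitem{DHN} L.~D\k{a}browski, P.~M.~Hajac and S.~Neshveyev, \emph{Noncommutative Borsuk--Ulam-type conjectures revisited}, J. Noncommut. Geom. \textbf{14} (2020).

\bibitem{tDTG} T.~tom Dieck, \emph{Transformation Groups}, de Gruyter, 1987.

\bibitem{tDAT} T.~tom Dieck, \emph{Algebraic Topology}, European Mathematical Society, 2008.

\bibitem{Dold} A.~Dold, \emph{Partitions of unity in the theory of fibrations}, Ann. of Math. \textbf{78} (1963), 223--255.

\bibitem{Ferry} S.~Ferry, \emph{Homotopy, simple homotopy and compacta}, Topology \textbf{19} (1980), 101--110.

\bibitem{HM} K.~H.~Hofmann and S.~A.~Morris, \emph{The Structure of Compact Groups}, de Gruyter, 1998.

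\bibitem{Lazard} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES \textbf{26} (1965).

\bibitem{Mather} M.~Mather, \emph{Counting homotopy types of manifolds}, Topology \textbf{4} (1965), 93--94.

\bibitem{Meyer} D.~M.~Meyer, \emph{$\ZZ/p$-equivariant maps between lens spaces and spheres}, Math. Ann. \textbf{312} (1998), 197--214.

\bibitem{Milnor} J.~Milnor, \emph{Construction of universal bundles, II}, Ann. of Math. \textbf{63} (1956), 430--436.

\bibitem{Ostrand} P.~A.~Ostrand, \emph{Covering dimension in general spaces}, General Topology Appl. \textbf{1} (1971), 209--221.

\bibitem{Passer} B.~Passer, \emph{Free actions on $C^*$-algebra suspensions and joins by finite cyclic groups}, Indiana Univ. Math. J. \textbf{67} (2018).

\bibitem{RS} D.~M.~Roberts and D.~Stevenson, \emph{Simplicial principal bundles in parametrized spaces}, New York J. Math. \textbf{22} (2016), 405--440.

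\bibitem{Serre} J.-P.~Serre, \emph{Sur la dimension cohomologique des groupes profinis}, Topology \textbf{3} (1965), 413--420.

\bibitem{SerreGC} J.-P.~Serre, \emph{Galois Cohomology}, Springer, 1997.

\bibitem{Stevenson} D.~Stevenson, \emph{Classifying theory for simplicial parametrized groups}, arXiv:1203.2461.

\bibitem{Stolz} S.~Stolz, \emph{The level of real projective spaces}, Comment. Math. Helv. \textbf{64} (1989), 661--674.

\end{thebibliography}

\end{document}
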